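\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{assumptions}{Assumptions}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathcal D}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eqd}{\overset{d}{=}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Localization on the Bethe Lattice for Bernoulli and Other Singular Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Anderson model on the Bethe lattice with connectivity $K\ge2$, assuming only that the single site distribution has finite, nonzero variance. We prove a Wegner estimate at every energy and every disorder: the density of states is locally bounded, even for Bernoulli potentials. We deduce that summability of a fractional moment of the Green's function at a single energy implies dynamical localization near that energy. This gives localization at band edges for the Anderson--Bernoulli model, including a regime where it coexists with absolutely continuous spectrum. It also gives complete localization at large disorder for every bounded distribution whose atoms are small.
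\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2010).} Primary 82B44; Secondary 47B80, 60H25.

\medskip\noindent\textbf{Keywords.} Anderson--Bernoulli model, Bethe lattice, dynamical localization, Wegner estimate.

\section{Introduction}

Let $\B$ be the Bethe lattice with connectivity $K$, that is, the infinite tree of constant degree $K+1$. We fix an origin $0$ and write $|x|=d(0,x)$. The Anderson Hamiltonian on $\ell^2(\B)$ is
\begin{equation}
(Hu)(x)=\sum_{y:\,d(x,y)=1}u(y)+V(x)u(x),
\end{equation}
where the $V(x)$ are independent real random variables with distribution $\mu$. Up to normalization, this is the Bethe strip of Klein and Sadel \cite{KS2} with width one. Almost surely its spectrum is $\Sigma=[-2\sqrt K,2\sqrt K]+\supp\mu$. A basic example is the Anderson--Bernoulli model of a binary alloy,
\begin{equation}\label{bern}
\mu=(1-p)\delta_0+p\delta_\lambda,\qquad 0<p<1,\quad\lambda>0.
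\end{equation}

One expects a transition between extended, ballistic states and localized states, whether or not $\mu$ is smooth. The first half of this picture is well established. Klein proved absolutely continuous spectrum \cite{K2} and ballistic motion \cite{K1} at weak disorder with no regularity of $\mu$, and Klein and Sadel extended both results to strips \cite{KS1,KS2}. Other approaches are in \cite{ASW,FHS}. Absolutely continuous spectrum on $\ZZ^d$, $d\ge3$, for uniformly distributed potentials is the subject of the recent preprint \cite{O}.

The second half has required regularity. The proofs of localization on $\B$ known to us \cite{AM,A} average over a single $V(x)$, and need $\mu$ to be at least H\"older continuous. The finer results on the phase diagram \cite{AW,AL,DS} assume a bounded density. On $\ZZ^d$, singular distributions have been treated in one dimension and on strips \cite{CKM,KLS}, at the spectral edge \cite{DiS,LZ,LLZ} following the continuum result \cite{BK}, and at large disorder when the potential takes many values \cite{I}. For $d\ge2$ these works use multiscale analysis, whose probability estimates cannot absorb exponential volume growth. On trees, Bernoulli localization is known for radial potentials \cite{DFS}, which reduce to one dimension. We know of no such result for independent potentials.

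In this article we remove the regularity hypothesis. The following assumptions are in force throughout.

\begin{assumptions}\
\begin{enumerate}[\upshape(I)]
\item $K\ge2$.
\item $\mu$ has finite, nonzero variance.
\end{enumerate}
\end{assumptions}

Let $P_I$ be the spectral projection of $H$ on $I$. We say that $H$ is \emph{dynamically localized at $E$} if there are an open interval $I\ni E$ and constants $C,a>0$ such that the spectrum in $I$ is almost surely pure point and
\begin{equation}\label{DL}
\E\Big(\sup_{|\varphi|\le1}\big|\langle x|\varphi(H)P_I|0\rangle\big|^2\Big)\le C K^{-|x|}e^{-a|x|}\quad\text{for all }x\in\B.
\end{equation}
The supremum is over Borel functions. In particular, the mean square displacement $r_I^2(t)=\sum_x|x|^2|\langle x|e^{-itH}P_I|0\rangle|^2$ satisfies $\E\sup_t r_I^2(t)<\infty$.

\begin{theorem}\label{main}\
\begin{enumerate}[\upshape(i)]
\item Let $E_0$ be a band edge, in the sense that $\dist(E_0,\supp\mu)=2\sqrt K$. Then $H$ is dynamically localized at $E_0$ if
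\begin{equation}\label{edge}
\int\frac{d\mu(v)}{|v-E_0|-\sqrt K}<\frac1K.
\end{equation}
\item Consider \eqref{bern} with $\lambda>(\sqrt K-1)^2$, and let $J\subset(-2\sqrt K,2\sqrt K)$ be a compact interval. For all small $p>0$, $H$ is dynamically localized at $\max\Sigma=\lambda+2\sqrt K$, and its spectrum in $J$ is almost surely purely absolutely continuous.
\item There is $\varepsilon_K>0$ with the following property. Let $U$ be a bounded random variable whose atoms all have mass less than $\varepsilon_K$, and let $\mu$ be the distribution of $\lambda U$. For all large $\lambda$, $H$ has pure point spectrum almost surely, and \eqref{DL} holds with $I=\RR$.
\end{enumerate}
\end{theorem}

In (i) and (ii) the edge is an endpoint of an interval contained in $\Sigma$, so the localized spectrum is not empty. For \eqref{bern}, condition \eqref{edge} holds at the top of the spectrum whenever $p<K^{-1/2}$ and $\lambda$ is large. For $K=2$ and a fair coin it holds for all $\lambda>2$. The absolute continuity in (ii) is a consequence of \cite{DS}, and the new assertion there is localization. Together with \cite{K2}, part (iii) gives a metal--insulator transition for potentials taking finitely many values.

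Theorem~\ref{main} follows from a general criterion. For $z=E+i\eta$ with $\eta>0$, let $G(x,y;z)=\langle x|(H-z)^{-1}|y\rangle$.

\begin{theorem}\label{crit}
Let $E\in\RR$, and suppose that for some $s\in(0,1)$
\begin{equation}\label{FM}
\liminf_{\eta\downarrow0}\sum_{x\in\B}\E|G(0,x;E+i\eta)|^s<\infty.
\end{equation}
Then $H$ is dynamically localized at $E$.
\end{theorem}

For regular densities, Aizenman and Warzel \cite{AW} showed that a criterion of this form is essentially complementary to delocalization. We do not prove such a converse here, and for \eqref{bern} we verify \eqref{FM} only near band edges. Some restriction on the atoms is needed for \eqref{FM}. Indeed, at $E=\lambda+2\sqrt K$ the random walk expansion bounds $|G(0,x;E)|$ from below by the product of $(E-V(y))^{-1}$ over the path from $0$ to $x$. Hence \eqref{FM} fails there for every $\lambda$ once $p\ge2K^{-1/2}$.

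The main work goes into the next theorem. Let $\Gamma(z)$ be the diagonal Green's function at the root of a rooted tree in which every vertex has $K$ children. The theorem says that such a branch acts on the rest of $\B$ like a random potential with a bounded density.

\begin{theorem}\label{weg}
For every $E_*<\infty$ there is $C=C(K,\mu,E_*)$ such that, for $|E|\le E_*$ and $0<\eta\le1$,
\begin{equation}\label{dens}
\E\,\im\frac1{t-\Gamma(E+i\eta)}\le\frac{C}{1+t^2}\quad\text{for all }t\in\RR.
\end{equation}
Moreover, $\E\langle0|P_I|0\rangle\le C|I|$ for all intervals $I\subset(-E_*,E_*)$.
\end{theorem}

No assumption is made on the strength of the disorder. For $K=1$ the conclusion is false: at large $\lambda$ the integrated density of states of \eqref{bern} is not Lipschitz \cite{ST,CKM}. On $\B$, earlier bounds need a regular $\mu$, as in \cite{AK}, or weak disorder, as in \cite{K2}.

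The proof uses the branching of the tree twice. The left side of \eqref{dens} is a multiple of the density of a real random variable $X$, and $1/X$ is distributed as a sum containing $K$ independent copies of $X$. We first show that $X$ cannot escape to infinity as $\eta\downarrow0$. We then show that its Fourier transform decays, uniformly in $z$. An $L^2$ inequality turns any such decay into a bounded density.

Several ingredients have precedents. The variable $X$ appears in \cite{MD,DS}. The $L^2$ identities of Section~\ref{sec-weg} are a real-space form of the unitarity of the supersymmetric Fourier transform in \cite{K2,KS2}. Controlling the fluctuations of $\im\Gamma$ by a logarithmic quantity is an idea of \cite{ASW}, and our inequality was suggested by the star--edge entropy comparison in \cite{BS}. Lemma~\ref{gap} is an uncertainty principle in the spirit of \cite{SVW}. Renewal arguments for the Fourier decay of stationary measures are due to Li \cite{Li}. Once Theorem~\ref{weg} is available, the passage to localization follows \cite{A,G,ASFH}.

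Section~\ref{sec-pre} sets up the recursion for $X$, and Section~\ref{sec-tight} proves its tightness. Section~\ref{sec-prod} studies the associated random matrix products. Theorems~\ref{weg}, \ref{crit} and \ref{main} are proved in Sections~\ref{sec-weg}, \ref{sec-crit} and \ref{sec-main}.

\section{Green's functions and Cauchy projections}\label{sec-pre}

Fix $E_*$ and let $\DD=\{E+i\eta:|E|\le E_*,\ 0<\eta\le1\}$. Unless stated otherwise, $z\in\DD$, and constants $C,c>0$ depend only on $K,\mu,E_*$ and on the exponent $s$ when one is present. A random variable is called \emph{tight} if it is bounded in probability, uniformly in $z\in\DD$ and in any other parameters on which it depends.

Let $G^{(v)}$ be the Green's function with the vertex $v$ deleted. A \emph{branch} at $v$ is a component of $\B\setminus\{v\}$. Its \emph{self-energy} is $G^{(v)}(y,y)$, where $y$ is the neighbor of $v$ in the branch. The self-energies at $v$ are independent copies of $\Gamma$, independent of $V(v)$. They lie in the upper half plane $\CC_+$ and are bounded by $1/\eta$. The resolvent identity gives
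\begin{equation}\label{rec}
G(0,0)=\Big(V-z-\sum_{i=1}^{K+1}\Gamma_i\Big)^{-1},\qquad
\Gamma=\Big(V-z-\sum_{i=1}^{K}\Gamma_i\Big)^{-1},
\end{equation}
where in each formula $V$ is the potential at the root and the $\Gamma_i$ are the self-energies of its branches. If $v$ is an interior vertex of the path from $x$ to $y$, with neighbors $v_-,v_+$ on that path, then
\begin{equation}\label{fact}
\begin{aligned}
G(v,y)&=-G(v,v)\,G^{(v)}(v_+,y),\\
G(x,y)&=G^{(v)}(x,v_-)\,G(v,v)\,G^{(v)}(v_+,y).
\end{aligned}
\end{equation}
These formulas also hold on subtrees. For the path $0=x_0,\dots,x_n=x$ they give
\begin{equation}\label{prod}
|G(0,x)|=|G(0,0)|\prod_{j=1}^n|\Gamma_{x_j}|,\qquad\Gamma_{x_j}=G^{(x_{j-1})}(x_j,x_j).
\end{equation}

For $\im w\ge0$, the \emph{Cauchy projection} of $w$ is $\cc(w)=\re w+\xi\im w$. Here $\xi$ is a standard Cauchy variable, chosen independently at each use. We have $\cc(w)+\cc(w')\eqd\cc(w+w')$ and $-1/\cc(w)\eqd\cc(-1/w)$. Also $\E\log|\cc(w)|=\log|w|$. Jensen's inequality and the inversion rule therefore give
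\begin{equation}\label{cau}
|w|^{-s}\le\E|\cc(w)|^{-s}\le C|w|^{-s},\qquad 0<s<1.
\end{equation}

Let $X=\cc(\Gamma(z))$, with distribution $\nu$ and density
\[
f(t)=\frac1\pi\,\E\,\im\frac1{t-\Gamma(z)}.
\]
By \eqref{rec},
\begin{equation}\label{real}
X\eqd\frac1Y,\qquad Y=W-X_1,\qquad W=V-E-\eta\xi-\sum_{i=2}^KX_i,
\end{equation}
where $X_1,\dots,X_K$ are copies of $X$, and $V,\xi,X_1,\dots,X_K$ are independent.

\section{An a priori bound}\label{sec-tight}

The results of this section do not use that the variance of $\mu$ is nonzero. Let $N$ be the density of states measure, $N(I)=\E\langle0|P_I|0\rangle$, and put $\mathcal L(z)=\int\log|t-z|\,dN(t)$. By Jensen's inequality,
\begin{equation}\label{Lup}
2\mathcal L(z)\le\log\big(K+1+\E|V-z|^2\big)\le C.
\end{equation}
We need the Bethe form of the Thouless formula; see \cite{HM} for related formulas.

\begin{lemma}\label{thou}
If $\Gamma_1,\Gamma_2$ are independent copies of $\Gamma(z)$, then
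\[
\mathcal L(z)=-\E\log|\Gamma|-\tfrac{K-1}2\,\E\log|1-\Gamma_1\Gamma_2|.
\]
\end{lemma}

\begin{proof}
Consider the analytic function on $\CC_+$
\[
\Psi(z)=\E\log\Big(V-z-\sum_{i=1}^{K+1}\Gamma_i\Big)-\tfrac{K+1}2\,\E\log(1-\Gamma_1\Gamma_2).
\]
The principal logarithms are defined, because the first argument lies in the lower half plane and $\Gamma_1\Gamma_2\notin[0,\infty)$. They are integrable locally uniformly in $z$, since $(|V|+|z|+K/\eta)^{-1}\le|\Gamma|\le1/\eta$ and $|1-\Gamma_1\Gamma_2|\ge\eta|\Gamma_1|$.

By \eqref{rec}, $G(0,0)=\tilde\Gamma/(1-\tilde\Gamma\Gamma_1)$, where $\tilde\Gamma$ is a copy of $\Gamma$ independent of $\Gamma_1$. Hence
\[
\Psi'=-\E\,G(0,0)-(K+1)\E\frac{\tilde\Gamma\Gamma_1'}{1-\tilde\Gamma\Gamma_1}+(K+1)\E\frac{\Gamma_2\Gamma_1'}{1-\Gamma_1\Gamma_2}=-\E\,G(0,0).
\]
This is also the derivative of $\int\log(t-z)\,dN(t)$. Both $\re\Psi(i\eta)$ and $\mathcal L(i\eta)$ equal $\log\eta+o(1)$ as $\eta\to\infty$, so $\re\Psi=\mathcal L$. Inserting the formula for $G(0,0)$ in the first term of $\re\Psi$ gives the lemma.
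\end{proof}

\begin{prop}\label{tight}
$\Gamma$, $X$ and $W$ are tight.
\end{prop}

\begin{proof}
Write $b=\im\Gamma$ and $b_i=\im\Gamma_i$, and set
\[
S'=\eta+b_1+\dots+b_K,\qquad S=S'+b_{K+1}.
\]
By \eqref{rec}, $b=|\Gamma|^2S'$. Hence $-2\E\log|\Gamma|=\E\log S'-\E\log b$. The Cauchy--Schwarz inequality gives
\[
|1-\Gamma_1\Gamma_2|^2\le\Big(1+\frac{|\Gamma_1|^2b_2}{b_1}\Big)\Big(1+\frac{|\Gamma_2|^2b_1}{b_2}\Big).
\]
Since $b_1/|\Gamma_1|^2$ is a copy of $S'$ independent of $b_2$, each factor is distributed as $S/S'$. Thus $\E\log|1-\Gamma_1\Gamma_2|\le\E\log S-\E\log S'$, and Lemma~\ref{thou} yields
\[
2\mathcal L\ge K\,\E\log S'-\E\log b-(K-1)\,\E\log S.
\]
We multiply by $K+1$ and use the symmetry among $b_1,\dots,b_{K+1}$:
\[
2(K+1)\mathcal L\ge\E\Big(K\sum_{i=1}^{K+1}\log(S-b_i)-\sum_{i=1}^{K+1}\log b_i-(K^2-1)\log S\Big).
\]
Order the variables as $b_{(1)}\ge\dots\ge b_{(K+1)}$. Then $S-b_{(1)}\ge b_{(2)}$, and $S-b_{(i)}\ge S/2$ for $i\ge2$. So the quantity in parentheses is at least
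\[
\log\frac S{b_{(1)}}+\sum_{i=2}^{K+1}\log\frac{b_{(2)}}{b_{(i)}}-K^2\log2\ \ge\ \log\frac{b_{(2)}}{b_{(K+1)}}-K^2\log2.
\]
Let $F(t)=\PP(\log b>t)$. If $\log b_1,\log b_2>t\ge\log b_3$, then $\log b_{(2)}>t\ge\log b_{(K+1)}$. By \eqref{Lup} we conclude that
\[
\int_\RR F(t)^2(1-F(t))\,dt\le\E\log\frac{b_{(2)}}{b_{(K+1)}}\le C.
\]
Hence for $0<\varepsilon<1/2$ there is an interval of length $C\varepsilon^{-2}$, whose location may depend on $z$, that contains $\log b$ with probability at least $1-2\varepsilon$. Now $|\Gamma|^2=b/S'\le b/b_1$, and $b,b_1$ have the same distribution. Therefore $\PP(\log|\Gamma|^2>C\varepsilon^{-2})\le4\varepsilon$. The claims for $X$ and $W$ follow.
\end{proof}

\section{Products of transfer matrices}\label{sec-prod}

The group $SL_2(\RR)$ acts on the projective line $\RR\cup\{\infty\}$ by M\"obius maps. We represent a point $t$ by a unit vector $\hat t$ parallel to $(t,1)$. We use the measure $dt/(1+t^2)$ and the metric
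\[
\chi(t,t')=|\det(\hat t,\hat t')|=\frac{|t-t'|}{\sqrt{(1+t^2)(1+t'^2)}}.
\]
Rotations preserve both. In general,
\begin{equation}\label{dist}
\chi(gt,gt')=\frac{\chi(t,t')}{\|g\hat t\|\,\|g\hat t'\|}.
\end{equation}
Let $W_1,W_2,\dots$ be independent copies of $W$, and put
\[
g_n=\begin{pmatrix}0&1\\-1&W_n\end{pmatrix},\qquad M_n=g_1\cdots g_n.
\]
Then $g_nt=1/(W_n-t)$ and $\|g_n\|\le1+|W_n|$. Throughout, $X'$ denotes a copy of $X$ independent of the $W_n$. By \eqref{real}, $M_nX'\eqd X$.

\subsection{A spectral gap}

The formula $(\pi(g)\phi)(t)=\phi(g^{-1}t)/\|g^{-1}\hat t\|$ defines a unitary, positivity preserving representation on $L^2(dt/(1+t^2))$.

\begin{lemma}\label{gap}
$\|\E\,\pi(M_n)\|\le Ce^{-cn}$.
\end{lemma}

\begin{proof}
We pass to $L^2(\RR,dt)$ by dividing by $\sqrt{1+t^2}$. Then $\E\,\pi(g_1)=\mathcal JT$, where
\[
(\mathcal J\phi)(t)=|t|^{-1}\phi(-1/t),\qquad(T\phi)(t)=\E\,\phi(t+W).
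\]
Let $h$ be the characteristic function of $\mu$, and let $R$ be the Fourier multiplier $|h|$. The operator $T$ is a Fourier multiplier of modulus at most $|h|$. Hence $\|(\mathcal JT)^2\|\le\|R\mathcal JR\|$, and it suffices to show that $\|R\mathcal JR\|<1$.

Otherwise there are unit vectors $\phi_j$ with $\|R\mathcal JR\phi_j\|\to1$. Since $0\le R\le1$, this forces $R\phi_j-\phi_j\to0$, and then $R\mathcal J\phi_j-\mathcal J\phi_j\to0$. The same holds with $R^{2m}$ in place of $R$.

Now $R^{2m}$ is convolution with the distribution of a sum $S_m$ of $m$ independent copies of $V-V'$, where $V'$ is an independent copy of $V$. By Jensen's inequality and the central limit theorem,
\[
\|1_{[-1,1]}R^{2m}\|^2\le\sup_t\PP(|S_m-t|\le1)\longrightarrow0\quad\text{as }m\to\infty.
\]
So $1_{[-1,1]}\phi_j$ and $1_{[-1,1]}\mathcal J\phi_j$ both tend to zero. This is impossible, since their squared norms add up to one.
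\end{proof}

\subsection{Non-concentration}

\begin{lemma}\label{hit}
For all points $t_0,t_1$, all $R\ge4$ and all $n\ge1$,
\[
\PP\big(\|M_n\|\le R,\ \chi(M_nt_0,t_1)\le R^{-6}\big)\le Ce^{-cn}.
\]
\end{lemma}

\begin{proof}
For $i=0,1$, let $\phi_i(t)=\chi(t,t_i)^{-1/2}$ if $\chi(t,t_i)\ge R^{-6}$, and $\phi_i(t)=0$ otherwise. Then $\|\phi_i\|^2\le C\log R$.

Suppose that $\|M\|\le R$ and that $t'=Mt_0$ satisfies $\chi(t',t_1)\le R^{-6}$. Consider points $t$ with $R^{-4}\le\chi(t,t')\le R^{-3}$. With a suitable choice of sign, $\|\hat t-\hat t'\|\le2R^{-3}$. Since $\|M^{-1}\|\le R$ and $\|M^{-1}\hat t'\|\ge1/R$, we get $\|M^{-1}\hat t\|\le2\|M^{-1}\hat t'\|$. By \eqref{dist}, $\chi(M^{-1}t,t_0)\ge R^{-6}$, and so
\[
(\pi(M)\phi_0)(t)=\chi(t,t')^{-1/2}\Big(\frac{\|M^{-1}\hat t'\|}{\|M^{-1}\hat t\|}\Big)^{1/2}\ge(2\chi(t,t'))^{-1/2}.
\]
The triangle inequality gives the same lower bound for $\phi_1(t)$. Integrating over these $t$, we find $\langle\phi_1,\pi(M)\phi_0\rangle\ge c\log R$.

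For every other $M$ this inner product is nonnegative. Taking expectations and applying Lemma~\ref{gap} finishes the proof.
\end{proof}

Define $\tau(\ell)=\sup_{z\in\DD}\PP(1+|W|>e^\ell)$. By Proposition~\ref{tight}, $\tau(\ell)\to0$ as $\ell\to\infty$.

\begin{lemma}\label{nc}\
\begin{enumerate}[\upshape(i)]
\item $1/\chi(X,t)$ is tight, uniformly in the point $t$.
\item $\tau(\ell)\le C\ell^{-3}$ for $\ell\ge1$.
\end{enumerate}
\end{lemma}

\begin{p}
\end{p}
\begin{proof}
Put $R=e^{n\ell}$, so that $\PP(\|M_n\|>R)\le n\tau(\ell)$. Writing $X=M_nX'$, Lemma~\ref{hit} gives
\[
\PP(\chi(X,t)\le R^{-6})\le Ce^{-cn}+n\tau(\ell).
\]
Choosing first $n$ and then $\ell$ large proves (i).

For (ii), write the variables in \eqref{real} as $X_i=M_n^{(i)}X_i'$, independently for $i=1,\dots,K$. If $|Y|\le R^{-6}$, then $X_i$ is within distance $R^{-6}$ of a point that is independent of $(M_n^{(i)},X_i')$. Lemma~\ref{hit} applies unless $\|M_n^{(i)}\|>R$ for every $i$. Since $K\ge2$,
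\[
\PP(|X|\ge R^6)=\PP(|Y|\le R^{-6})\le Ce^{-cn}+(n\tau(\ell))^2.
\]
For large $\ell$, the event $1+|W|>R^7$ forces one of $|V|,|\xi|,|X_2|,\dots,|X_K|$ to be at least $R^6$. Hence, for all large $\ell$ and all $n\ge1$,
\[
\tau(7n\ell)\le C_1e^{-c_1n}+C_1n^2\tau(\ell)^2.
\]
Choose $\varepsilon_0$ small, and then $\ell_0$ large with $\tau(\ell_0)\le\varepsilon_0$. Set
\[
\varepsilon_{j+1}=\varepsilon_j^{3/2},\qquad n_j=\big\lceil2c_1^{-1}\log(1/\varepsilon_j)\big\rceil,\qquad\ell_{j+1}=7n_j\ell_j.
\]
By induction $\tau(\ell_j)\le\varepsilon_j$. Since $\log\ell_j=O(j^2)$ while $\log(1/\varepsilon_j)$ grows exponentially, $\varepsilon_j\ell_{j+1}^3$ is bounded. As $\tau$ is nonincreasing, (ii) follows.
\end{proof}

\subsection{A decomposition at a prescribed scale}

The next proposition writes $\nu$ as a mixture of small M\"obius copies of itself, of any prescribed size.

\begin{prop}\label{ren}
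For every rotation $k$ and every $\rho\in(0,1]$, there are random $\beta\in\RR$ and $a\in(0,1]$, and a random rotation $k'$, jointly independent of $X'$, such that
\[
kX\eqd\beta+\rho\,a\,(k'X').
\]
The variable $1/a$ is tight, uniformly in $k$ and $\rho$.
\end{prop}

\begin{proof}
We first show that $\|M_n^\top u\|$ grows, for every unit vector $u$. Since $\pi(M)1\ge1/\|M\|$, Lemma~\ref{gap} gives $\E\|M_n\|^{-1}\le Ce^{-cn}$. Let $t_n$ be the direction most contracted by $M_n$, and let $u^\perp$ be the direction orthogonal to $u$. Then
\[
\|M_n^\top u\|\ge|\langle u,M_n\hat X'\rangle|\ge\|M_n\|\,\chi(X',t_n)\,\chi(M_nX',u^\perp).
\]
The reciprocals of the last two factors are tight by Lemma~\ref{nc}(i). So $\|M_n^\top u\|\to\infty$ in probability, and there are integers $m_j\le C(j+1)$ such that
\begin{equation}\label{grow}
\PP\big(\|M_{m_j}^\top u\|\ge e^{j+1}\big)\ge\tfrac12\quad\text{for all }j\ge0\text{ and all unit vectors }u.
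\end{equation}

Let $v_n=(kM_n)^\top(0,1)^\top$ be the bottom row of $kM_n$, so that $v_{n+1}=g_{n+1}^\top v_n$. Put $\Lambda=\rho^{-1/2}$. The stopping time $\sigma=\min\{n\ge0:\|v_n\|\ge\Lambda\}$ is finite almost surely.

Let $N_j$ count the times $n<\sigma$ with $\|v_n\|\ge\Lambda e^{-j-1}$. At each such time, \eqref{grow} gives conditional probability at least $1/2$ that $\sigma\le n+m_j$. Hence $\E N_j\le2m_j$. We decompose according to the size of $v_{\sigma-1}$ and use Lemma~\ref{nc}(ii). For $A\ge1$,
\begin{equation}\label{over}
\PP(\|v_\sigma\|>\Lambda e^A)\le\sum_{j\ge0}\E N_j\,\tau(A+j)\le C\sum_{j\ge0}\frac{j+1}{(A+j)^3}\le\frac CA.
\end{equation}

The images of $\nu$ under $M_n$ form a bounded measure-valued martingale, so optional stopping gives $M_\sigma X'\eqd X$. By the Iwasawa decomposition, $kM_\sigma$ acts as $t\mapsto\beta+\|v_\sigma\|^{-2}(k't)$, with $k'$ a rotation. We take $a=\Lambda^2/\|v_\sigma\|^2$ and apply \eqref{over}.
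\end{proof}

\section{The proof of Theorem~\ref{weg}}\label{sec-weg}

For $u>0$, set
\[
\Phi(u)=\sup_{z\in\DD}\ \sup_{k\in SO(2)}\big|\E\,e^{iu(kX)}\big|.
\]
This function is lower semicontinuous, hence measurable.

\begin{prop}\label{raj}
$\Phi(u)\to0$ as $u\to\infty$.
\end{prop}

\begin{proof}
Let $\Phi_\infty=\limsup_{u\to\infty}\Phi(u)$. We prove that $\Phi_\infty<1$ and that $\Phi_\infty\le\Phi_\infty^K$.

By Lemma~\ref{nc}(i), $kX$ is tight, and all weak limit points of its distributions are non-atomic. A non-atomic distribution has a characteristic function of modulus less than one away from the origin. By compactness, $\sup_{[a_0,1]}\Phi<1$ for every $a_0\in(0,1)$. Proposition~\ref{ren} with $\rho=1/u$ gives $|\E\,e^{iu(kX)}|\le\E\,\Phi(a)$. Choosing $a_0$ so that $\PP(a\ge a_0)\ge1/2$ uniformly, we obtain $\Phi_\infty<1$.

For the second inequality, we use \eqref{real} to write
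\[
kX\eqd\tilde k(Z),\qquad Z=-Y=\sum_{i=1}^KX_i-V+E+\eta\xi.
\]
Here $\tilde k(t)=k(-1/t)$ is again a rotation. Let $(\gamma,\delta)$ be its bottom row, and let $q=\gamma Z+\delta$. We have $|q|=\sqrt{1+Z^2}\,\chi(Z,\tilde k^{-1}\infty)$ and $-1/Z\eqd X$. So $q$ and $1/q$ are tight by Lemma~\ref{nc}(i).

We apply Proposition~\ref{ren} independently to each $X_i$, with $\rho=u^{-2/3}$ and the trivial rotation. This gives
\[
Z=Z_0+\rho\sum_{i=1}^Ka_i\,(k_i'X_i'),
\]
where $Z_0$, the $a_i$ and the $k_i'$ are jointly independent of $X_1',\dots,X_K'$. The last sum is tight. Put $q_0=\gamma Z_0+\delta$, so that $|q-q_0|\le|Z-Z_0|$. Then
\[
\tilde k(Z)-\tilde k(Z_0)=\frac{Z-Z_0}{qq_0}=\frac\rho{q_0^2}\sum_{i=1}^Ka_i\,(k_i'X_i')+\mathcal E,
\]
where $\mathcal E$ is of order $\rho^2$ in probability as $u\to\infty$, uniformly in $z$ and $k$. In particular $u\mathcal E\to0$. Integrating first over the $X_i'$, we get
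\[
\big|\E\,e^{iu(kX)}\big|\le\E\prod_{i=1}^K\Phi\big(u^{1/3}a_i/q_0^2\big)+o(1).
\]
Each argument of $\Phi$ tends to infinity in probability, uniformly in $z$ and $k$. Hence $\Phi_\infty\le\Phi_\infty^K$. As $K\ge2$, it follows that $\Phi_\infty=0$.
\end{proof}

We shall use an elementary inequality. Suppose that $g$ is the density of a sum of $r$ independent variables with distributions $\alpha_1,\dots,\alpha_r$. Then for $l=1,2$,
\begin{equation}\label{conv}
|t|^lg\le r^{l-1}\sum_{i=1}^r\alpha_1*\dots*(|t|^l\alpha_i)*\dots*\alpha_r.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{weg}]
Let $g$ be the density of $Y$. By \eqref{real}, $f(t)=t^{-2}g(1/t)$, and a change of variables gives
\[
\|f\|_2=\|tg\|_2,\qquad\|tf\|_2=\|g\|_2.
\]
Let $c_\eta$ be the density of $\eta\xi$, and let $g_0$ be the density of $-\eta\xi-\sum_{i=1}^KX_i$. Then $\|g\|_2\le\|g_0\|_2<\infty$. Applying \eqref{conv} to $Y$ with $l=1$, we obtain
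\[
\|f\|_2\le\E|V-E|\,\|g_0\|_2+\|tc_\eta\|_2+K\|tf\|_2\le C(1+\|g_0\|_2).
\]
Thus $\|f\|_2$ is finite. Since $K\ge2$, we have $\|g_0\|_2\le\|f*f\|_2$, and so
\begin{equation}\label{flat}
\|f\|_2\le C_2(1+\|f*f\|_2).
\end{equation}
By Proposition~\ref{raj} there is $u_0$, independent of $z$, such that $|\E\,e^{iuX}|\le1/(2C_2)$ for $|u|\ge u_0$. Plancherel's theorem gives $\|f*f\|_2\le\sqrt{u_0}+\|f\|_2/(2C_2)$. Inserting this in \eqref{flat} shows that $\|f\|_2\le C$.

Consequently $\|g\|_\infty\le\|f*f\|_\infty\le C$, and therefore $t^2f(t)=g(1/t)\le C$. Now \eqref{conv} with $l=2$ gives
\[
t^2g(t)\le C\big(\E(V-E)^2\,\|f*f\|_\infty+\|t^2c_\eta\|_\infty+\|t^2f\|_\infty\big)\le C.
\]
This means that $f\le C$, and \eqref{dens} is proved.

Finally, by \eqref{rec}, $\pi^{-1}\E\im G(0,0;z)$ is the density at zero of $Y-X_{K+1}$, where $X_{K+1}$ is one more independent copy of $X$. It is therefore at most $\|f\|_\infty$. Stieltjes inversion gives the bound on $\E\langle0|P_I|0\rangle$.
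\end{proof}

\section{The proof of Theorem~\ref{crit}}\label{sec-crit}

We take $E_*>|E|+1$. In the next lemma, an average over a branch replaces the usual average over a single potential.

\begin{lemma}\label{avg}
Let $1\le j\le K+1$, $\im w\ge0$, and $D=V-z-\Gamma_1-\dots-\Gamma_j-w$. Then
\[
\E\,\im\frac1D\le C,\qquad c\,(1+|w|)^{-s}\le\E|D|^{-s}\le C(1+|w|)^{-s}.
\]
\end{lemma}

\begin{proof}
By \eqref{dens} and \eqref{conv}, the density of $V-\re z-\eta\xi-X_1-\dots-X_j$ is at most $C/(1+t^2)$. Hence the density of $\cc(-D)$ is at most $C$ times the density of $\cc(w+i)$. Evaluating at zero gives the first bound, and \eqref{cau} gives the upper bound on $\E|D|^{-s}$. The lower bound follows from Proposition~\ref{tight}.
\end{proof}

Write $F_n(z)=\E|G(0,x;z)|^s$ for $|x|=n$. By \eqref{prod} and Lemma~\ref{avg}, $F_n\le C^{n+1}$. This holds for every exponent in $(0,1)$.

Suppose that we delete one branch at an endpoint of the path from $0$ to $x$, other than the branch containing the path. By \eqref{fact}, this only replaces $j=K$ by $j=K-1$ in a factor $1/D$, with the same $w$. By Lemma~\ref{avg}, the $s$-th moment stays between $cF_n$ and $CF_n$. For $n=0$ both moments are of order one.

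Now split a path of length $n+m+2$ at a vertex $v$ as in \eqref{fact}. The two outer factors are independent, and they do not involve $V(v)$ or the $K-1$ side branches at $v$. Averaging $|G(v,v)|^s$ over those variables gives $F_{n+m+2}\le C_3F_nF_m$. Thus $B_n=C_3K^{n+2}F_n$ satisfies
\begin{equation}\label{sub}
B_{n+m+2}\le B_nB_m.
\end{equation}

\begin{lemma}\label{open}
If \eqref{FM} holds, there are a bounded open interval $I\ni E$ and constants $\eta_0,a,C>0$ such that
\[
F_m(E'+i\eta)\le CK^{-m}e^{-am}\quad\text{for all }E'\in I,\ 0<\eta<\eta_0,\ m\ge0.
\]
\end{lemma}

\begin{proof}
Along some sequence $z_j=E+i\eta_j$ with $\eta_j\downarrow0$, the sums $\sum_nB_n(z_j)$ are bounded. Passing to a subsequence, we find a single $n$ with $B_n(z_j)\le1/4$ for all $j$. From now on constants may depend on $n$.

Let $\Omega=\{z\in\DD:B_n(z)<1/2\}$. By \eqref{sub}, $F_m\le CK^{-m}e^{-am}$ on $\Omega$. For $z,z'\in\Omega$, the resolvent identity and the Cauchy--Schwarz inequality give
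\begin{align*}
\E|G(0,x;z)-G(0,x;z')|^{s/2}&\le|z-z'|^{s/2}\sum_y\big(F_{|y|}(z)F_{d(y,x)}(z')\big)^{1/2}\\
&\le C|z-z'|^{s/2}.
\end{align*}
We take $|x|=n$ and interpolate with the a priori bound for an exponent in $(s,1)$. This yields $|B_n(z)-B_n(z')|\le C_4|z-z'|^\theta$ on $\Omega$, for some $\theta>0$.

Choose $\delta\in(0,1)$ with $C_4\delta^\theta\le1/8$, and then $j$ with $\eta_j<\delta/2$. On the part of $\Omega$ within distance $\delta$ of $z_j$ we have $B_n\le3/8$. Since $B_n$ is continuous on $\DD$, this part is both open and closed in the connected set $\{z\in\DD:|z-z_j|<\delta\}$. So it is the whole set. We take $I=(E-\delta/2,E+\delta/2)$ and $\eta_0=\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
Let $I$ be as in Lemma~\ref{open}. By Theorem~\ref{weg}, its endpoints are almost surely not eigenvalues. Let $0=x_0,\dots,x_n=x$ be a path, and let $z=E'+i\eta$ with $E'\in I$ and $\eta<\eta_0$.

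We first prove that the spectrum in $I$ is pure point. We have
\[
\im G(0,0)\ge|G(0,0)|^2\im\Gamma_{x_1},\qquad\im\Gamma_{x_1}=\eta\sum_y|G^{(0)}(x_1,y)|^2.
\]
We keep either the term $y=x$ or the term $y=x_1$ in the last sum, and use \eqref{fact}. For $n\ge2$ this gives
\[
\eta|G(0,x)|^2\le\im G(0,0)\,\min\big\{1,|G^{(x_1)}(x_2,x)|^2\big\}.
\]
Conditionally on the branch at $0$ that contains $x_1$, the expectation of $\im G(0,0)$ is at most $C$, by Lemma~\ref{avg}. Hence
\begin{equation}\label{graf}
\eta\,\E|G(0,x)|^2\le CF_{n-2}\le CK^{-n}e^{-an}.
\end{equation}
We integrate the identity $\im G(0,0)=\eta\sum_x|G(0,x)|^2$ over $I$, take expectations, and let $\eta\downarrow0$. By \eqref{graf}, the limit commutes with the sum over $x$. For an eigenvalue $e$, write $P_e(x,y)=\langle x|P_{\{e\}}|y\rangle$. Wiener's theorem gives
\[
\E\langle0|P_I|0\rangle=\E\sum_x\sum_{e\in I}|P_e(0,x)|^2=\E\sum_{e\in I}P_e(0,0).
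\]
So the spectral measure at $0$ is almost surely pure point in $I$. By homogeneity the same is true at every vertex.

To prove \eqref{DL}, let $n\ge1$. For eigenvalues $e\in I$ with $p_e=P_e(0,0)>0$, put $r_e=|P_e(0,x)|/p_e$. The supremum of $|\langle x|\varphi(H)P_I|0\rangle|$ is at most $Q=\sum_ep_er_e$, and $Q\le1$. Moreover $\sum_ep_er_e^2\le\sum_eP_e(x,x)\le1$. By H\"older's inequality,
\[
Q^2\le Q^{2-s}\le\sum_ep_er_e^s.
\]
For every real $t$, $\eta\,G(0,y;e+\eta t+i\eta)\to-P_e(0,y)/(t+i)$ as $\eta\downarrow0$. We apply Fatou's lemma near each eigenvalue, and again to the expectation:
\[
\E\sum_ep_er_e^s\le\liminf_{\eta\downarrow0}\frac1\pi\int_I\E\Big(\im G(0,0)\,\Big|\frac{G(0,x)}{G(0,0)}\Big|^s\Big)\,dE'.
\]
The ratio equals $-G^{(0)}(x_1,x)$, so it depends only on the branch containing $x_1$. By Lemma~\ref{avg}, the integrand is at most $CF_{n-1}$. Lemma~\ref{open} now gives \eqref{DL}.
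\end{proof}

\section{The proof of Theorem~\ref{main}}\label{sec-main}

In each case we verify \eqref{FM} and apply Theorem~\ref{crit}.

\begin{proof}[Proof of \textup{(i)}]
Let $z=E_0+i\eta$. We use \eqref{rec} inductively on finite truncations of a branch, and then remove the truncation. This gives
\begin{equation}\label{pos}
|\Gamma_{x_j}|\le\frac1{|V(x_j)-E_0|-\sqrt K}\le\frac1{\sqrt K},\qquad|G(0,0)|\le\frac{\sqrt K}{K-1}.
\end{equation}
By \eqref{edge}, $\int(|v-E_0|-\sqrt K)^{-s}d\mu(v)<1/K$ for $s$ close to one. Now \eqref{FM} follows from \eqref{prod} and independence.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
Let $E_0=\lambda+2\sqrt K$, so that $E_0>K+1$ and \eqref{pos} holds. Define $w_0=K^{-1/2}$ and $w_{l+1}=1/(E_0-Kw_l)$. This sequence decreases to the smaller root of $Kw^2-E_0w+1$, which is less than $1/K$. Fix $l\ge1$ and $s<1$ with $w_l^s<1/K$.

Put $\gamma_j=w_l$ if $V$ vanishes on the first $l$ generations of the branch rooted at $x_j$, and $\gamma_j=1$ otherwise. Then $|\Gamma_{x_j}|\le\gamma_j$, and for small $p$
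\[
\E\,\gamma_j^{sl}\le w_l^{sl}+pK^l<K^{-l}.
\]
The $\gamma_j$ with $j$ in a fixed residue class modulo $l$ are independent. H\"older's inequality therefore gives $\E\prod_{j=1}^n\gamma_j^s\le(\E\,\gamma_1^{sl})^{n/l}$, and \eqref{FM} follows.

For the interval $J$ we quote the elliptic estimate of \cite[Section~4]{DS}, which uses no regularity of $\mu$. It implies the following: there are $c,C>0$ such that, if $\E V=0$ and $\E V^4\le\beta^4$ with $\beta\le c$, then $\E(\im\Gamma(E+i\eta))^{-2}$ is bounded uniformly for $|E|\le2\sqrt K-C\sqrt\beta$ and $0<\eta<\beta^2$. This applies to $V-p\lambda$ when $p$ is small. Since $|G(0,0)|\le1/\im\Gamma_1$, the integral $\int_{J'}\E|G(0,0;E+i\eta)|^2dE$ stays bounded as $\eta\downarrow0$, for an open interval $J'\supset J$. As in \cite{K2}, the spectrum in $J$ is then purely absolutely continuous almost surely.
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
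We may assume that $|U|\le1$ and $\lambda\ge2\sqrt K$, so that $\Sigma\subset[-2\lambda,2\lambda]$. The hypothesis on the atoms provides $\delta\in(0,1)$ with $\sup_t\PP(|U-t|\le\delta)\le\varepsilon_K$. Let $|E|\le2\lambda$, $0<\eta\le1$ and $0<s\le1/4$. In this proof constants depend only on $K$. Set
\[
m=\sup_{t\in\RR}\E|W-t|^{-s},
\]
which is finite because $\eta>0$. By \eqref{real}, $\E|Y-t|^{-s}\le m$ for all $t$. We shall bound $m$ in terms of itself.

For real $T$ and $t\ne0$ we have
\begin{equation}\label{elem}
\frac{T^2}{|T-t|}\le|T|+\frac1{|1/T-1/t|},\qquad\frac1{|1/T-1/t|}\le|T|+\frac{T^2}{|T-t|}.
\end{equation}
Since $1/X\eqd Y$, the first inequality bounds $\sup_t\E(T^2/|T-t|)^s$ by $2m$ when $T=X$. It bounds the same quantity by a constant when $T=\eta\xi$. Next,
\[
Y^2\le(K+2)\Big(9\lambda^2+(\eta\xi)^2+\sum_{i=1}^KX_i^2\Big).
\]
For each random term on the right we condition on the other summands of $Y$. This gives $\sup_t\E(Y^2/|Y-t|)^s\le C\lambda^{2s}(1+m)$. The same bound holds for $\E|Y|^s$. By the second inequality in \eqref{elem} with $T=Y$,
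\begin{equation}\label{near}
\E|X-t|^{-s}\le C_K\lambda^{2s}(1+m)\quad\text{for all }t\in\RR.
\end{equation}
For $|t|\ge1$ we have $|1/Y-t|^{-1}\le|t|^{-1}(1+|Y-1/t|^{-1})$, and hence
\begin{equation}\label{far}
\E|X-t|^{-s}\le|t|^{-s}(1+m).
\end{equation}

Since $K\ge2$, the variable $W$ contains $X_2$. Conditionally on $\xi,X_3,\dots,X_K$, we can write $W-t=(\lambda U-t')-X_2$ with $t'$ fixed. Assume $\lambda\delta\ge1$. We use \eqref{near} when $|\lambda U-t'|\le\lambda\delta$, and \eqref{far} otherwise:
\[
m\le\big(\varepsilon_KC_K\lambda^{2s}+(\lambda\delta)^{-s}\big)(1+m).
\]
Choose $\varepsilon_K=1/(256K^3C_K)$ and $s=\log(8K)/\log\lambda$. For large $\lambda$ we have $s\le1/4$ and $\delta^{-s}\le2$. Then $m\le(1+m)/(2K)$, so $m\le1/(2K-1)<1/K$.

Finally, we integrate the factors in \eqref{prod} one at a time, starting from the origin. At each vertex we average over the potential and the side branches, with the rest of the tree fixed. By \eqref{cau}, each such average is at most $m$. Thus $\E|G(0,x;E+i\eta)|^s\le m^{|x|+1}$, and \eqref{FM} holds at every $E\in[-2\lambda,2\lambda]$. Finitely many of the intervals given by Theorem~\ref{crit} cover $\Sigma$, which proves \eqref{DL} with $I=\RR$.
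\end{proof}

\end{document}
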